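\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\mathrm e}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\fS}{\mathfrak S}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator*{\Res}{Res}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{The singular series of three primes:\\ a secondary term and the optimal error exponent}
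\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $R_3(h)$ be the sum of the centred Hardy--Littlewood singular series over triples in $[1,h]$. La Bret\`eche proved that $R_3(h)\sim\frac94h(\log h)^2$. We show that the expansion of $R_3(h)$ contains a secondary term $Ch^{2/3}$, with an explicit $C>0$. The remaining error is $\Omega_\pm(h^{5/8})$, and it is $O(h^{5/8+\eps})$ for all $\eps>0$ if and only if the Riemann hypothesis holds. We prove the corresponding statements for $k$-tuples, for every odd $k\geq 5$.
\end{abstract}

\section{Introduction}

Let $\cD=\{d_1,\dots,d_k\}$ be a set of $k$ integers, occupying $\nu_p(\cD)$ classes modulo $p$. Hardy and Littlewood \cite{HL} conjectured that $\prod_j\Lambda(n+d_j)$ has mean value
$$\fS(\cD):=\prod_p\Big(1-\frac1p\Big)^{-k}\Big(1-\frac{\nu_p(\cD)}p\Big).$$
With $\Lambda-1$ in place of $\Lambda$, the prediction becomes $\fS_0(\cD):=\sum_{\mathcal J\subset\cD}(-1)^{k-|\mathcal J|}\fS(\mathcal J)$. The moments of primes in short intervals are then governed by the sums
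$$R_k(h):=\sum_{\substack{1\leq d_1,\dots,d_k\leq h\\ d_j\text{ distinct}}}\fS_0(\{d_1,\dots,d_k\}),$$
where $h\geq2$ is an integer. Put $B:=1-\gamma-\log2\pi$ and $A:=B+1$, and let $\mu_k$ be the $k$th moment of the standard Gaussian law. Montgomery and Soundararajan \cite{MS}, building on \cite{MV86}, proved that
$$R_k(h)=\mu_k(-h\log h+Ah)^{k/2}+O(h^{k/2-1/(7k)+\eps}).$$
For $k=2$ one has \cite[(16)]{MS}
\begin{equation}\label{R2}
R_2(h)=-h\log h+Ah+O(h^{1/2+\eps}).
\end{equation}
The error here is $O(h^{5/12+\eps})$ under the Riemann hypothesis, by Vaughan \cite{V}, and $\Omega_\pm(h^{1/4})$, by Goldston and Suriajaya \cite{GS}.

For odd $k$ we have $\mu_k=0$. Kuperberg \cite{K} obtained $R_3(h)\ll h(\log h)^5$, and Bloom and Kuperberg \cite{BK} obtained $R_k(h)\ll h^{(k-1)/2}(\log h)^{O(1)}$. The first asymptotic formula is due to La Bret\`eche \cite{Br}:
\begin{equation}\label{dlB}
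R_3(h)=\frac94h(\log h)^2+O\big(h(\log h)(\log\log h)^{12}\big).
\end{equation}

Our purpose is to find what lies below the terms of order $h$. Let $\gamma_1$ be the Stieltjes constant, so that $\zeta(1+x)=1/x+\gamma-\gamma_1x+\cdots$, and put
\begin{align*}
P(x)&:=\frac94x^2-6x+\frac{25}4-\frac{\pi^2}{16}-\frac32\Big(\gamma^2+2\gamma_1+\sum_p\frac{(\log p)^2}{(p-1)^2}\Big),\\
C&:=\frac{\sqrt3\,\Gamma(1/3)\,\zeta(1/3)}{(2\pi)^{1/3}\,\Gamma(2/3)^3\,\zeta(2/3)}\prod_p\frac{1-1/p}{1+p^{-1/3}}\,G_p(2/3,0),
\end{align*}
where $G_p$ is the elementary factor \eqref{Gp}. Let $\Theta$ be the supremum of the real parts of the zeros of $\zeta$, and let
$$\vartheta:=\max\{\Theta,\ \tfrac12+\tfrac14\Theta\}.$$

\begin{theorem}\label{main}
We have $C>0$. Define $\Delta(h)$ by
$$R_3(h)=hP(\log h-B)+Ch^{2/3}+\Delta(h).$$
\begin{enumerate}
\item[\rm(i)] $\Delta(h)\ll_\eps h^{\vartheta+\eps}$ for every $\eps>0$, and $\Delta(h)\ll h\,\e^{-c\sqrt{\log h}}$ for some $c>0$.
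\item[\rm(ii)] $\Delta(h)=\Omega_\pm(h^{5/8})$.
\item[\rm(iii)] The Riemann hypothesis holds if and only if, for every $\eps>0$,
\begin{equation}\label{RH}
R_3(h)=hP(\log h-B)+Ch^{2/3}+O_\eps(h^{5/8+\eps}).
\end{equation}
\end{enumerate}
\end{theorem}

No hypothesis is made in this theorem. By (ii), the exponent $5/8$ cannot be lowered, and $R_3(h)-hP(\log h-B)>Ch^{2/3}$ for infinitely many $h$. The preprint \cite{OAI} states that $\Theta\leq7/8$; with this input, (i) gives $\Delta(h)\ll h^{7/8+\eps}$. A proof of the Riemann hypothesis has also been announced by Alp\"oge, as reported in \cite[\S6.2]{Guo}. We have not examined it; it would make \eqref{RH} unconditional. Neither result is used in our proofs. We do not claim that the exponent in (i) is sharp if the Riemann hypothesis fails.

The same phenomena occur in every odd order.

\begin{theorem}\label{odd}
Let $k\geq5$ be odd and $\eps>0$. Then
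$$R_k(h)=\binom k3\mu_{k-3}(-h\log h+Ah)^{(k-3)/2}\big\{R_3(h)+O_{k,\eps}(h^{1/2+\eps})\big\}.$$
Consequently Theorem \ref{main} remains true when $R_3(h)$ is replaced by the quantity in braces.
\end{theorem}

The leading term agrees with \cite[Conjecture 1.2]{Br}. What matters here is that the error is smaller than $h^{5/8}$, so that the secondary term and the optimal exponent pass to $R_k(h)$.

We now describe the method. As in \cite{K,Br}, we reach a sum over rational solutions of $\alpha_1+\alpha_2+\alpha_3=0$. We damp each denominator $q$ by $q^{-\lambda}$ and take a Mellin transform in $h$. The result is an infinite combination of sums of one homogeneous function over plane lattices, that is, of Eisenstein series. From each we subtract the constant terms attached to the lines $\alpha_i=0$. The remainder continues to $\Re s>3/5$, apart from a factor $1/\zeta(s)$. The constant terms add up to an Euler product which resembles $\prod_p(1+p^{1-2s}+p^{1-3s}+\cdots)$. It contains $\zeta(3s-1)/\zeta(4s-2)$, whence the exponents $2/3$ and $5/8$. The oscillations follow from Landau's theorem, as in \cite{GS}.

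Theorem \ref{odd} rests on a bound for cumulants. From Bloom and Kuperberg \cite{BK} we take the idea of decomposing the denominators into relative greatest common divisors, revealing the fractions in a well-chosen order, and using the spacing of Farey fractions. Our additional saving comes from the connectivity of the tuples which support a cumulant.

Section 2 collects the auxiliary results. Sections 3 and 4 treat sums of three and of $k$ fractions, and Sections 5 and 6 complete the proofs.

\section{Technical lemmas}

We write $\e(x):=\e^{2\pi ix}$ and $x_+:=\max(x,0)$. The letter $\lambda$ denotes a small complex parameter, and
$$s=\sigma+i\tau,\qquad \eta:=\Re\lambda,\qquad w:=s+3\lambda=\kappa+it .$$
For $T\geq1$ and fixed $\kappa$, we put $\|F\|_T^2:=T^{-1}\int_{T\leq1+|t|\leq2T}|F|^2\dd t$. The number $\eps>0$ is arbitrarily small and may change from line to line.

\subsection{A mean value over a lattice}

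Let $L\subset\R^2$ be a lattice of covolume $1$, with shortest non-zero vector $v$. Its points lie on lines parallel to $v$, at mutual distance $1/|v|\gg|v|$. Hence
\begin{equation}\label{count}
|n|\geq1/|v|\gg1\quad(n\in L\smallsetminus\R v),\qquad \#\{n\in L\smallsetminus\R v:|n|\leq X\}\ll X^2 .
\end{equation}

\begin{lemma}\label{mean}
Let $R\ll T^{1/2}$, and let $c_n\ll1$ be supported on the $n\in L\smallsetminus\R v$ with $|n_1|\asymp|n_2|\asymp R$. Then, uniformly in $L$,
$$\Big\|\sum_nc_n|n_1n_2|^{\pm it}\Big\|_T\ll R\log2T.$$
\end{lemma}

\begin{proof}
We may assume that $1/|v|\ll R$ and that $n_1n_2$ has constant sign. By the Fej\'er kernel, the square of the norm is bounded by a constant times the number of pairs with $n_1n_2-n_1'n_2'\ll R^2/T\ll1$. Put $x=n-n'$ and $y=n+n'$. It suffices to count the pairs $x,y\in L$, not both on $\R v$, such that
$$|x|,|y|\ll R,\qquad x_1y_2+x_2y_1\ll1 .$$
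There are $O(R^2)$ pairs with $x=0$ or $y=0$. For the others, let $x_0,y_0$ be the primitive vectors in the directions of $x,y$. By symmetry we may assume that $|y_0|\geq\max(|x_0|,1/|v|)$.

Given $x$, the point $y$ lies in a symmetric convex set of area $O(R/|x|)$. Either this set contains $O(R/|x|)$ lattice points, or all its lattice points are multiples of one vector. By \eqref{count}, the number of pairs is therefore
$$\ll\sum_{0<|x|\ll R}\frac R{|x|}+\sum_{|x_0|\ll R}\frac R{|x_0|}\cdot\frac R{\max(|x_0|,1/|v|)}\ll R^2\log2T.\qedhere$$
\end{proof}

\subsection{Sums of homogeneous functions}

Let $e_1,e_2,e_3$ be pairwise independent primitive vectors of $L$, and complete each $e_i$ to a basis $(e_i,e_i')$. Put
$$L':=L\smallsetminus\bigcup_i\R e_i,\qquad r:=\min_{n\in L'}|n|,\qquad Y:=2+\max_i|e_i|.$$
Let $f$ be a smooth function on $\R^2\smallsetminus\{0\}$ which depends holomorphically on $w$, is homogeneous of degree $-2w$, and vanishes on the lines $\R e_i$. For $\kappa>1$, define
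$$\cC_i(f):=\sum_{j\neq0}\int_\R f(je_i'+xe_i)\dd x,\qquad \cE(L,f):=\frac{w-1}w\Big(\sum_{n\in L'}f(n)-\sum_{i=1}^3\cC_i(f)\Big).$$

\begin{lemma}\label{eis}
The function $\cE(L,f)$ extends holomorphically to $\kappa>0$. Fix $0<\eta\leq1/10$, let $3/5\leq\kappa\leq1+\eta/8$, and put $\mathcal H:=Y^{\eta/2}(1+r^{-2\kappa})$. The following bounds are uniform in $L$ and the $e_i$, the hypotheses being made for $T\leq1+|t|\leq2T$ and all $j\geq0$.

{\rm(a)} If the derivatives of $f$ of order $j$ are $O_j(T^j)$ on the unit circle, then $\|\cE(L,f)\|_T\ll T^{3/5+\eps}\mathcal H$.

{\rm(b)} Let $1\leq\Omega\leq T^{1-\eps}$ and $f(y)=|y_1y_2|^{-w}\psi_w(y_2/y_1)$. Suppose that $\psi_w$ is supported in a subset of $\{|z|\asymp1\}$ of measure $O(1/\Omega)$, and that $\psi_w^{(j)}\ll_j\Omega^j$. Then $\|\cE(L,f)\|_T\ll T^{\eps}\mathcal H$.
\end{lemma}

\begin{proof}
Choose a smooth $W$ supported in $[1/2,2]$ with $\sum_RW(x/R)=1$ for $x>0$, where $R$ runs over $2^\Z$. Put $f_R(y):=f(y)W(|y|/R)$ and
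$$\hat f_R(\xi):=\int f_R(y)\e(y_1\xi_2-y_2\xi_1)\dd y=R^{2-2w}\hat f_1(R\xi).$$
Poisson summation gives $\sum_Lf_R=\sum_L\hat f_R$ and $\cC_i(f_R)=\sum_{j\in\Z}\hat f_R(je_i)$. Hence, for any $R_0\in2^\Z$, we have $\cE=\frac{w-1}w(\Sigma_1-\Sigma_2+\Sigma_3-2\Sigma_4)$, with
\begin{align*}
\Sigma_1&:=\sum_{R<R_0}\sum_{n\in L'}f_R(n),&\Sigma_2&:=\sum_{R<R_0}\sum_i\cC_i(f_R),\\
\Sigma_3&:=\sum_{R\geq R_0}\sum_{\xi\in L'}\hat f_R(\xi),&\Sigma_4&:=\sum_{R\geq R_0}\hat f_R(0).
\end{align*}
The sums $\Sigma_1,\Sigma_2$ are finite, and $\Sigma_3$ converges for all $w$. With $W_+(x):=\sum_{R\geq1}W(x/R)$, polar coordinates give
$$(2w-2)\Sigma_4=R_0^{2-2w}\Big(\int_{|y|=1}f\Big)\int_0^\infty W_+'(x)x^{2-2w}\dd x .$$
This proves the continuation. The last integral decays faster than any power of $T$, so $\Sigma_4$ is negligible when $1\ll R_0\ll T$.

We make three observations. The points of $L'\cap\R v$ contribute $O(r^{-2\kappa})$ to $\Sigma_1$. Next, $\cC_i(f_R)=0$ unless $R|e_i|\gg1$. Finally, by \eqref{count},
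\begin{equation}\label{count2}
\sum_{\xi\in L'}(1+|\xi|/X)^{-3}\ll X^2+X/r\qquad(X>0).
\end{equation}

(a) Take $R_0\asymp T^{3/4}$. By \eqref{count}, the rest of $\Sigma_1$ is $\ll\sum_{1\ll R<R_0}R^{2-2\kappa}\ll T^{3/5}$. Trivially $\cC_i(f_R)\ll R^{2-2\kappa}$, so that $\Sigma_2\ll T^{3/5}+Y^{\eta/2}$. The second derivative test in the radial variable gives $\hat f_1(\xi)\ll T^{-1/2}$, and integration by parts gives $\hat f_1(\xi)\ll_j(1+|\xi|/T)^{-j}$. Thus $\hat f_1(\xi)\ll T^{-1/2+\eps}(1+|\xi|/T)^{-3}$, and \eqref{count2} yields
$$\Sigma_3\ll T^\eps\big(R_0^{-2\kappa}T^{3/2}+R_0^{1-2\kappa}T^{1/2}/r\big)\ll T^{3/5+\eps}\mathcal H.$$

(b) Take $R_0\asymp T^{1/2}$. Mellin inversion in the variables $y_1$ and $y_2/y_1$ gives
\begin{equation}\label{mel1}
f_1(y)=|y_1y_2|^{-1/2-it}\int a_t(\chi)\chi(y_1,y_2)\dd\chi,
\end{equation}
where $\chi$ runs over the unitary characters of $(\R^*)^2$. If $\chi$ has frequencies $x_1,x_2$ in these two variables, then $a_t(\chi)\ll\Omega^{-1}(1+|x_1|)^{-2}(1+|x_2|/\Omega)^{-2}$. Hence $\int\sup_t|a_t(\chi)|\dd\chi\ll1$. The Fourier transform is unitary and inverts dilations, so Tate's local functional equation gives
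\begin{equation}\label{mel2}
\hat f_1(\xi)=|\xi_1\xi_2|^{-1/2+it}\int a_t^*(\chi)\overline\chi(\xi_2,\xi_1)\dd\chi,\qquad|a_t^*|=|a_t|.
\end{equation}
Moreover $\hat f_1(\xi)\ll(T+|\xi|)^{-3}$ outside a region $|\xi_1|\asymp|\xi_2|\asymp T$. This is clear for bounded $T$. For large $T$, one partial derivative of the phase is $\gg T+|\xi|$ outside that region, and each integration by parts gains $\Omega/(T+|\xi|)\leq(T+|\xi|)^{-\eps}$.

Apply Minkowski's inequality in \eqref{mel1} and then Lemma \ref{mean}. The points outside $\R v$ contribute
$$\ll\sum_{1\ll R<R_0}R^{1-2\kappa}\log2T\ll\log2T$$
to $\|\Sigma_1\|_T$. In $\Sigma_3$, we treat the points outside $\R v$ with $|\xi_1|\asymp|\xi_2|\asymp T/R$ by \eqref{mel2} and Lemma \ref{mean}. The same region contains $O(T/(Rr))$ points of $L'\cap\R v$, and at these $\hat f_1(R\xi)\ll1/T$. For all other points we use \eqref{count2}. Thus
$$\|\Sigma_3\|_T\ll\sum_{R\geq R_0}R^{1-2\kappa}(\log2T+1/r)\ll T^\eps\mathcal H.$$
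Lastly, let $R|e_i|\gg1$. By \eqref{mel2}, the sum $\sum_j\hat f_1(jRe_i)$ is, up to $O(T^{-2})$, a superposition of Dirichlet polynomials $\sum_jc_jj^{2it}$ of length $O(T)$ with $c_j\ll1/T$. The classical mean value theorem gives $\|\cC_i(f_R)\|_T\ll R^{2-2\kappa}T^{-1/2}$. Therefore $\|\Sigma_2\|_T\ll Y^{\eta/2}$.
\end{proof}

\subsection{Continuation in the parameter}

The next lemma is a form of the local tube theorem of Bochner.

\begin{lemma}\label{tube}
Let $F(s,\lambda)$ be holomorphic and $O(|s|^{-2})$ for $\sigma>4$, $|\lambda|<\lambda_0$. Let $\sigma_0,\delta\in(0,1)$. Suppose that $F$ extends holomorphically to $\sigma>\sigma_0$, $|\lambda|<\lambda_0$, $\Re\lambda>0$. Then it extends holomorphically to $\sigma>\sigma_0+\delta$, $|\lambda|<\lambda_1$, for some $\lambda_1>0$.

Let $0<b\leq1/2$, and suppose also that, for each fixed $\eta>0$, the integral
\begin{equation}\label{L1}
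\int_\R|F(\sigma+i\tau,\lambda)|(1+|\tau|)^b\dd\tau
\end{equation}
is bounded for $\sigma>\sigma_0$, $\Re\lambda=\eta$. Then it is bounded for $\sigma>\sigma_0+\delta$, $\lambda=0$.
\end{lemma}

\begin{proof}
Put $a=\lambda_0/2$, $\eta=a\delta/36$ and $\omega(z)=-6z^2/a^2-12z/a$. Consider the rectangle $-a\leq\Re z\leq\eta$, $|\operatorname{Im}z|\leq a$. We have $\Re\omega\geq-\delta/2$ on the whole rectangle, and $\Re\omega\geq5$ on its left, top and bottom sides. For $\sigma>5$ and small $\lambda$, Cauchy's formula on its boundary gives
$$F(s,\lambda)=\frac1{2\pi i}\oint F\big(s+\omega(z)-\omega(\lambda),z\big)\frac{\mathrm dz}{z-\lambda}.$$
The right-hand side is holomorphic for $\sigma>\sigma_0+\delta$ and small $\lambda$. The last assertion follows on integrating it in $\tau$.
\end{proof}

\subsection{Two Euler products}

For a prime $p$ we abbreviate $\varpi:=1/(p-1)$ and $z:=p^{-\lambda}$. Define
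$$\cA_p:=\frac1{1-p^{s-3}}-\frac{p^{3-w}}{(p-1)^3},\qquad \cB_p:=\frac1{1-p^{s-3}}+\frac{p^{3-w+\lambda}}{(p-1)^2},$$
\begin{align}
G_p(s,\lambda)&:=\Big(1-\frac2p\Big)\cA_p+\Big(1-\frac1p\Big)\cB_p\Big(\frac2{p^{2-w+\lambda}-1}+\frac1{p^{w+\lambda}-1}\Big),\label{Gp}\\
H_p(s,\lambda)&:=\frac{1+\varpi z^2}{1-p^{s-2}}+p^{2-s}\varpi^2\big(2z^2-(1-\varpi)z^3\big).\label{Hp}
\end{align}

\begin{lemma}\label{euler}
Let $3/5+\delta\leq\kappa\leq11/10$, with $|\lambda|$ small in terms of $\delta>0$. The products $G:=\prod_pG_p$ and $H:=\prod_pH_p$ are continued by
$$G=\frac{\zeta(2w-1)\zeta(3w-1)\zeta(w+\lambda)\zeta(2-w+\lambda)^2}{\zeta(w)\zeta(4w-2)}G^*,\qquad
H=\frac{\zeta(2-s)\zeta(1+2\lambda)\zeta(s+2\lambda)^2}{\zeta(w)}H^*,$$
where $G^*,H^*$ are bounded, holomorphic, absolutely convergent Euler products. For $5/8\leq\sigma\leq1$, the factors $G_p(s,0)$ do not vanish, and they are positive when $s$ is real.
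\end{lemma}

\begin{proof}
The factorizations follow from
\begin{align*}
G_p&=(1+p^{1-2w})(1+p^{-w-\lambda})-p^{-w}+2p^{w-2-\lambda}+O(p^{-11/10})\\
&=(1+p^{1-2w})\big(1+p^{-w-\lambda}-p^{-w}+p^{1-3w}+2p^{w-2-\lambda}\big)+O(p^{-11/10}+p^{2-5\kappa}),\\
H_p&=1+p^{s-2}+p^{-1-2\lambda}+2p^{-s-2\lambda}-p^{-w}+O(p^{-11/10}).
\end{align*}
With $y=p^{-s}$ we have
$$G_p(s,0)=\frac{p^3y\,Q_p(y)}{(p-1)^3(p^3y-1)(p^2y-1)(1-y)},\qquad Q_p(y)=c_3y^3-c_2y^2+c_1y+c_0,$$
where
\begin{align*}
c_3&=p^4(p^2-p-1),&c_2&=p^2(p^3-p-3),\\
c_1&=p(p^4-3p^3+4p^2+p-6),&c_0&=(p-2)(p^2-p-1).
\end{align*}
We must exclude roots with $1/p\leq|y|\leq p^{-5/8}$. The non-zero roots of $Q_2=4y(4y^2-3y+2)$ are non-real, of modulus $2^{-1/2}$.

Let $p\geq3$. Then $c_1/c_3\geq(p-2)/p^2$, whence $4c_1c_3>p^{10}>c_2^2$ and $Q_p>0$ on $[0,\infty)$. Since $Q_p$ increases on $(-\infty,0]$, it has a single real root $-y_0$, and $0<y_0\leq c_0/c_1\leq p^{-2}$. The two other roots satisfy $|y|^2=c_0/(c_3y_0)\geq c_1/c_3$. This exceeds $p^{-5/4}$ for $p\geq7$, and also for $p=5$, where $c_1/c_3=349/2375$. Finally $Q_3=405y^3-189y^2+99y+5$ is negative at $-1/21$, so that $|y|^2>21/81>3^{-5/4}$.
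\end{proof}

\subsection{Ordering a weighted hypergraph}

This subsection is needed only for Theorem \ref{odd}. Suppose that we are given $t_1,\dots,t_k\in[0,1]$, and weights $x_I\geq0$ for the sets $I\subset\{1,\dots,k\}$ with $|I|\geq2$. Let $c(S)$ be the total weight of the $I$ which meet both $S$ and its complement $S^c$. For disjoint $S,S'$, put
$$\iota(S,S'):=c(S)+c(S')-c(S\cup S')=\sum_{I\text{ meets }S\text{ and }S'}x_I(1+1_{I\subset S\cup S'}).$$
The second expression shows that $\iota$ is non-decreasing and subadditive in each argument. Also $\iota(S,S^c)=2c(S)$. We omit braces around small sets. Put
$$\mathfrak e_2=\mathfrak e_3:=1,\qquad \mathfrak e_4:=\tfrac32,\qquad \mathfrak e_k:=\tfrac k2-1\quad(k\geq5).$$

\begin{lemma}\label{order}
Suppose that $c(S)\geq\min_{i\in S}t_i$ for every non-empty proper subset $S$. Then there is an ordering of $\{1,\dots,k\}$ such that, if $S_i$ is the set of predecessors of $i$,
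$$\sum_i\big(t_i-\iota(i,S_i)\big)_+\leq \mathfrak e_k .$$
\end{lemma}

\begin{proof}
Call the $i$th summand the cost of $i$. Put $\ell_i=1-t_i$ and $\rho(i,S)=\ell_i+\iota(i,S)$. The gain of $i$ is $\min(1,\rho(i,S_i))$, which is $1$ minus its cost. The last element has cost $0$, which settles $k=2$. If $k=3$, start with an element $a$ maximizing $c(a)$. Then $\iota(b,a)\geq c(b)\geq t_b$ for $b\neq a$, so the second element also has cost $0$.

\smallskip
\emph{The case $k=5$.} We need a total gain of $7/2$. Write $\ell_S=\max_{i\in S}\ell_i$, and for $|S|=3$ put $\delta_S=\frac12\min(\ell_S,\ell_{S^c})$. By hypothesis $c(S)\geq1-2\delta_S$, so subadditivity gives
$$\sum_{i\notin S}\rho(i,S)\geq\ell_{S^c}+2c(S)\geq2-2\delta_S.$$
If $S$ is placed first, the last two elements can therefore be given total gain at least $2-\delta_S$. It suffices to find an ordered triple $S$ with gain at least $\frac32+\delta_S$.

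Suppose first that $\rho(b,a)\geq1$ for some pair with $\ell_a\geq\ell_b$. By subadditivity, some third element $d$ has $\iota(d,ab)\geq\frac23c(ab)\geq\frac23(1-\ell_a)$. The triple $(a,b,d)$ has gain at least $\min(2,\frac53+\frac13\ell_a+\ell_d)$. This suffices, since $\delta_S\leq\frac12\max(\ell_a,\ell_d)$.

Suppose now that there is no such pair. The sum of the $\rho(i,S_i)$ along any ordering of a set $S$ placed first is $\Psi(S):=\sum_{i\in S}(\ell_i+c(i))-c(S)$. A uniformly random triple $S$ splits $I$ with probability at most $3|I|/10$. Hence
$$\E\,\Psi(S)\geq\tfrac35\sum_i\ell_i+\tfrac3{10}\sum_ic(i)\geq\tfrac32+\tfrac3{10}\sum_i\ell_i,\qquad\E\,\delta_S\leq\tfrac15\sum_i\ell_i .$$
So some triple has $\Psi(S)\geq\frac32+\delta_S$. By subadditivity, the values of $\Psi$ on its three pairs add up to at least $\Psi(S)+\sum_{i\in S}\ell_i\geq\frac32+3\delta_S$. Choose a pair with $\Psi(ab)\geq\frac12+\delta_S$ and $\ell_a\geq\ell_b$, and start with $a,b$. The gain of $S$ is then $\min(\Psi(S),\Psi(ab)+1)\geq\frac32+\delta_S$.

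\smallskip
\emph{The cases $k=4$ and $k\geq6$.} Here $\mathfrak e_k=\mathfrak e_{k-1}+\frac12\geq k/3$, and we use induction.

Suppose that $\iota(a,b)\geq\frac12$ for some pair. Merge $a,b$ into one element $v$, with $t_v=\min(t_a,t_b)$. The hypothesis is preserved, so the new system has an ordering of cost at most $\mathfrak e_{k-1}$. Let $S$ be the set of predecessors of $v$. By subadditivity we may assume that $\rho(a,S)\geq\frac12\rho(v,S)$. We also have
$$\rho(b,S\cup a)\geq\tfrac12,\qquad\rho(a,S)+\rho(b,S\cup a)\geq\rho(v,S)+\tfrac12 .$$
These three inequalities show that replacing $v$ by $a,b$ raises the gain by at least $\frac12$. Hence it raises the cost by at most $\frac12$.

Suppose finally that $\iota(a,b)<\frac12$ for all pairs. We show that, in a uniformly random ordering, each $i$ has expected cost at most $\frac13$. Put $d=c(i)\geq t_i$; we may assume that $d>0$. We have $\iota(i,S_i)=d+Y$ with $Y=\sum_{I\ni i}x_I\epsilon_I$, where $\epsilon_I$ is $-1$ if $i$ comes first in $I$, $1$ if it comes last, and $0$ otherwise. The variable $Y$ is symmetric and $|Y|\leq d$. So the expected cost is at most $(t_i/2d)\,\E|Y|$.

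If $|I|\geq4$ then $\E|\epsilon_I|\leq\frac12$. Since $\epsilon_{ijl}=\frac12(\epsilon_{ij}+\epsilon_{il})$, the other sets contribute $Y'=\sum_ju_j\epsilon_{ij}$ with $0\leq u_j\leq\frac12\iota(i,j)<\frac14$. Put $u=\sum_ju_j$. For $j\neq l$ and $x,y\geq0$,
$$\E|x\epsilon_{ij}+y\epsilon_{il}|=\tfrac23(x+y)+\tfrac13|x-y|.$$
If $\max u_j\leq u/2$, the vector $(u_j)$ is a convex combination of vectors with two entries $u/2$, and $\E|Y'|\leq\frac23u$. Otherwise it is a convex combination of vectors with entries $\max u_j$ and $u-\max u_j$, and $\E|Y'|\leq\frac13u+\frac16$. Therefore
$$\E|Y|\leq\E|Y'|+\tfrac12(d-u)\leq\max(\tfrac23d,\tfrac12d+\tfrac16).$$
As $t_i\leq\min(1,d)$, the expected cost is at most $\frac13$.
\end{proof}

\section{First counting method: three fractions}

\subsection{Preliminaries}

Put $\xi_p(n):=\frac p{p-1}1_{p\nmid n}-1$ and $\Lambda_\lambda(n):=\prod_{p\leq y}(1+p^{-\lambda}\xi_p(n))$. For $|\cD|\leq3$, let $\fS_\lambda(\cD)$ be the limit as $y\to\infty$ of the mean value of $\prod_{d\in\cD}\Lambda_\lambda(n+d)$. At $\lambda=0$ this is $\fS(\cD)$; in this section and in Section 5 the subscript always refers to $\lambda$. It is an Euler product, with factors $1+O(p^{-1+3|\lambda|})$ at the primes dividing a difference of elements of $\cD$, and $1+O(p^{-2+3|\lambda|})$ at the others. For $|\lambda|<1/10$ it is therefore holomorphic, and $O(n^\eps)$ if $\cD$ has diameter $n$.

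For real $h>0$, put
$$S_2(h):=2\sum_{n\geq1}(h-n)_+\fS_\lambda(\{0,n\}),\qquad S_3(h):=6\sum_{0<m<n}(h-n)_+\fS_\lambda(\{0,m,n\}),$$
and $U(h,\lambda):=S_3(h)-3hS_2(h)+2h^3$. When $\lambda=0$ and $h$ is an integer, we have $R_2=S_2-h(h-1)$ and $R_3=S_3-3(h-2)S_2+2h(h-1)(h-2)$. Hence
\begin{equation}\label{RU}
R_3(h)=U(h,0)+6R_2(h)-2h .
\end{equation}
We study
$$\cU(s,\lambda):=\int_1^\infty\big(U(h,\lambda)-2h^3\big)h^{-s-1}\dd h\qquad(\sigma>3).$$
The integrand would vanish for $h\leq1$. Termwise integration shows that $\cU\ll|s|^{-2}$ for $\sigma\geq4$.

In the rest of this section, $\delta>0$ is small, $|\lambda|$ is small in terms of $\delta$, and $\eta>0$. Implied constants may depend on $\delta$, $\eps$ and, locally uniformly, on $\eta$. For a reduced fraction, put $c_\lambda(a/q):=\mu(q)q^{-\lambda}/\varphi(q)$. Define
$$Z(s,\lambda):=\sum_{\substack{\alpha_1,\alpha_2,\alpha_3\in\Q^*\\ \alpha_1+\alpha_2+\alpha_3=0}}\ \prod_{i=1}^3\frac{c_\lambda(\alpha_i)}{\alpha_i}\sum_{i=1}^3\sgn(\alpha_i)|\alpha_i|^s,$$
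$$g_3(s):=-\frac{(2\pi)^s\Gamma(1-s)\sin(\pi s/2)}{4\pi^3s},\qquad g_2(s):=\frac{(2\pi)^{s-1}}{\Gamma(s+1)\sin(\pi s/2)}.$$
In vertical strips, both $g_j(s)$ are $O(|\tau|^{-\sigma-1/2})$ for $|\tau|\geq1$. Finally, let
$$\mathfrak m(\lambda):=\prod_p\big(1+3\varpi z^2-\varpi(1-\varpi)z^3\big)=-\Res_{s=1}H(s,\lambda).$$

\begin{lemma}\label{mellin}
In the strip $1-3\eta<\sigma<1$, the series $Z$ converges absolutely and $\cU$ is continued by
\begin{equation}\label{UZ}
\cU=g_3Z-3g_2H .
\end{equation}
In the half-plane $\kappa>1$, the only poles of $\cU$ are simple poles at $3$ and $1$, with residues $-2$ and $2\mathfrak m(\lambda)$, and a pole of order at most two at $1-2\lambda$. Moreover $\cU\ll|\tau|^{-5/4}$ for $\kappa\geq1+\eta/16$, $|\tau|\geq1$.
\end{lemma}

\begin{proof}
Write $\alpha=xn$, with $x\in\Q_{>0}$ and $n$ a primitive integer vector. The $n_i$ are pairwise coprime. Only $v_p(x)\geq-1$ contributes, and when $v_p(x)=-1$ the prime $p$ divides the denominator of $\alpha_i$ exactly when $p\nmid n_i$. Summing over $x$, we get
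\begin{equation}\label{Zn}
Z=\sum_{\substack{n\text{ primitive},\ n_i\neq0\\ n_1+n_2+n_3=0}}\frac{\sum_i\sgn(n_i)|n_i|^s}{n_1n_2n_3}\prod_{p\nmid n_1n_2n_3}\cA_p\prod_{p\mid n_1n_2n_3}\cB_p .
\end{equation}
If all terms are replaced by their absolute values, the Euler product is $O(|n|^{3(1-\kappa+\eta)_++\eps})$ for $\kappa>1$. Also $\sum_{|n|\asymp N}|n_1n_2n_3|^{-1}\ll N^{-1+\eps}$. So the range $|n|\asymp N$ contributes $O(N^{\sigma-1+\eps}+N^{2-2\kappa+\eps})$, which proves absolute convergence.

For finite $y$, let $X_j(x):=\sum_{x<n\leq x+h}\Lambda_\lambda(n)^j$, and let $\E$ be the mean over real $x$. The truncated versions of $S_2$ and $S_3$ are $\E(X_1^2-X_2)$ and $\E(X_1^3-3X_1X_2+2X_3)$. Since $\E X_1=h$, that of $U$ is
$$\E(X_1-h)^3-3\,\E\big((X_1-h)X_2\big)+2\,\E X_3 .$$
We expand in Fourier series, using
$$\xi_p(n)=-\varpi\sum_{0<a<p}\e(an/p),\qquad \xi_p^2=\varpi-(1-\varpi)\xi_p,$$
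and let $y\to\infty$. This gives $U=V_3-3V_2+2\mathfrak m(\lambda)h$, where
\begin{align*}
V_3&=\sum_{\substack{\alpha_i\in\Q^*\\ \alpha_1+\alpha_2+\alpha_3=0}}\prod_ic_\lambda(\alpha_i)\frac{\sin\pi h\alpha_i}{\pi\alpha_i},\\
V_2&=\sum_{\alpha=a/q\in\Q^*}\mu(q)^2\Big(\frac{\sin\pi h\alpha}{\pi\alpha}\Big)^2\prod_{p\nmid q}(1+\varpi z^2)\prod_{p\mid q}\varpi^2\big(2z^2-(1-\varpi)z^3\big).
\end{align*}
Here $\prod_i\sin\pi h\alpha_i=-\frac14\sum_i\sin2\pi h\alpha_i$. Let $1-2\eta<\sigma<1$. The inequality $|\sin x|\leq|x|^\sigma$ justifies the passage to the limit and shows that $V_j\ll h^\sigma$. The Mellin transforms of $\sin x$ and $\sin^2x$ give
$$\int_0^\infty V_3h^{-s-1}\dd h=g_3Z,\qquad\int_0^\infty V_2h^{-s-1}\dd h=g_2H.$$
On the other hand, $\cU$ is continued to $\sigma>1-2\eta$ by
$$\cU=\int_1^\infty(V_3-3V_2)h^{-s-1}\dd h+\frac{2\mathfrak m(\lambda)}{s-1}-\frac2{s-3}.$$
Since $U=2h^3$ for $h\leq1$, the last two terms equal the missing integral over $(0,1)$ when $\sigma<1$. This proves \eqref{UZ}, and Lemma \ref{euler} gives the poles. The final bound follows from \eqref{UZ} and the convexity bound for $\zeta$ when $\sigma\leq1-\eta$, and then from the Phragm\'en--Lindel\"of principle.
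\end{proof}

\subsection{Decomposition into lattices}

On the plane $x_1+x_2+x_3=0$, with the measure $\mathrm dx_1\mathrm dx_2$, consider
$$\Phi:=\Phi_{12}+\Phi_{13}+\Phi_{23},\qquad\Phi_{ij}(x):=|x_1x_2x_3|^{-2\lambda}\sgn(x_ix_j)|x_ix_j|^{-s}.$$
It is even and homogeneous of degree $-2w$. Let $m=(m_1,m_2,m_3)$ run over triples of pairwise coprime positive integers, and put $M=m_1m_2m_3$. The integer points of the plane with $m_i\mid n_i$ form a lattice $L_m$ of covolume $M$. We take $e_3=m_1m_2(1,-1,0)$, and $e_1,e_2$ symmetrically. Thus $L_m'$ consists of the points with $n_1n_2n_3\neq0$. Put
$$J(s,\lambda):=\int_\R\Phi(-x,x-1,1)\dd x .$$
Near $0$ the integrand is $O(|x|^{-2\eta}(1+|x|^{1-\sigma}))$, and similarly near $1$. At infinity it is $O(|x|^{-4\eta}(|x|^{-2\sigma}+|x|^{-1-\sigma}))$. So $J$ is holomorphic for $3/5\leq\kappa\leq11/10$ and all small $\lambda$, whatever the sign of $\eta$. For $1-4\eta<\sigma<1-2\eta$ the three terms can be integrated separately. With $v=s+2\lambda$ and Euler's beta function, we find
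\begin{equation}\label{J}
\begin{split}
J={}&-4\cos^2(\pi v/2)\,\mathrm B(1-v,2v-1)-2\,\mathrm B(1-2\lambda,1-v)\\
&-2\,\mathrm B(1-2\lambda,v+2\lambda-1)+2\,\mathrm B(1-v,v+2\lambda-1).
\end{split}
\end{equation}
This persists by continuation. Put $K:=2g_3J$. Stirling's formula and the reflection formula give
\begin{equation}\label{K}
K(s,\lambda)\ll|\tau|^{-\sigma-1}\quad(|\tau|\geq1),\qquad K(s,0)=\frac{(2\pi)^{s-1}\Gamma(2s-1)}{s\,\Gamma(s)^3\sin(\pi s/2)}.
\end{equation}

We write $M=ad^2$ with $d=\prod_{p^2\mid M}p$, and put $\beta^+(M):=a^{-1-\eta}d^{-2\kappa}$.

\begin{lemma}\label{decomp}
There are coefficients $\beta(M)$ such that $\zeta(w)\beta(M)$ is holomorphic in $(s,\lambda)$ and
\begin{equation}\label{beta}
\zeta(w)\beta(M)M^{-w}\ll M^\eps\beta^+(M)\qquad(3/5\leq\kappa\leq1+\eta).
\end{equation}
For $1<\kappa<1+\eta$ they satisfy, with absolute convergence,
$$Z=\sum_m\beta(M)\sum_{n\in L_m'}\Phi(n),\qquad\sum_m\beta(M)\,\cC_i(\Phi)=2JG,$$
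where $\cC_i$ is formed with the lattice $L_m$.
\end{lemma}

\begin{proof}
Put $u=p^{1-w+\lambda}$, so that $|u|\geq1$. Let $\psi_0=\cA_p$, and $\psi_j=\cB_pu^{-j}$, $b_j=\psi_j-\psi_{j-1}$ for $j\geq1$. By \eqref{Zn}, $Z$ is the sum over primitive $n$ of $\Phi(n)\prod_p\psi_{v_p(n_1n_2n_3)}$. Let $L^{i,j}$ be the lattice defined by $p^j\mid n_i$, and $L^0$ the lattice of all integer points of the plane. The factor at $p$, including the condition of primitivity, is
$$\cA_p(1_{L^0}-1_{pL^0})+\sum_{i=1}^3\sum_{j\geq1}b_j(1_{L^{i,j}}-1_{pL^{i,j-1}}).$$
We expand the product. For $\kappa>1$ this is legitimate: the terms attached to a given $n$ have total size $O(|n|^\eps)$, and $\sum_{|n|\asymp N}|\Phi(n)|\ll N^{2-2\kappa+\eps}$. Dilating a lattice by $p$ multiplies the sum of $\Phi$ by $p^{-2w}$. The first formula follows, with $\beta(M)=\prod_p\beta_p(v_p(M))$ and
$$\beta_p(0)=\cA_p-p^{-2w}(\cA_p+3b_1),\qquad\beta_p(j)=b_j-p^{-2w}b_{j+1}\quad(j\geq1).$$
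We have $\cA_p=1-p^{-w}+O(p^{-3/2})$ and $\cB_p=1+u+O(|u|/p)$. Hence $b_1\ll|u|^{-1}+p^{-3/5}$, and $b_j\ll|u|^{2-j}$ for $j\geq2$. Therefore
$$\beta_p(0)=1-p^{-w}+O(p^{-6/5}),\quad\frac{\beta_p(1)}{p^{\kappa}}\ll p^{-1-\eta},\quad\frac{\beta_p(j)}{p^{j\kappa}}\ll p^{-2\kappa-(j-2)(1+\eta)}\quad(j\geq2),$$
which proves \eqref{beta}.

By homogeneity, $\cC_3(\Phi)=2J\zeta(2w-1)m_3^{1-2w}/(m_1m_2)$. The sum over $m$ converges absolutely by \eqref{beta}. With $X=p^{1-2w}$, its Euler factor is
$$\frac1{1-X}\Big(\beta_p(0)+\sum_{j\geq1}\beta_p(j)(2p^{-j}+X^j)\Big)=\Big(1-\frac2p\Big)\psi_0+\Big(1-\frac1p\Big)\sum_{j\geq1}\psi_j(2p^{-j}+X^j),$$
by partial summation. This is $G_p$.
\end{proof}

\subsection{Short vectors on average}

For $0<\theta\leq1$, we use the area-preserving coordinates
\begin{equation}\label{coord}
(y_1,y_2)=(\theta^{1/2}x_1,\theta^{-1/2}x_3).
\end{equation}
Let $r_\theta(m)$ be the least length, in these coordinates, of a point of $M^{-1/2}L_m'$.

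\begin{lemma}\label{short}
Let $\varrho\in\{\frac15,\frac13\}$ and $\frac2{3+\varrho}+\delta\leq\kappa\leq1+\eta/8$. Then
$$\sum_m\beta^+(M)M^{\eta/4+\eps}\big(1+r_\theta(m)^{-2\kappa}\big)\ll\theta^{-\varrho\kappa-\eps}.$$
\end{lemma}

\begin{proof}
Write $m_i=a_id_i^2$ as above, and restrict to $a_i\asymp A_i$, $d_i\asymp D_i$. Put $A_0=A_1A_2A_3$, $D=D_1D_2D_3$ and $M_0=A_0D^2$. If $r_\theta(m)\leq x\leq1$, there is $n\in L_m'$ with
$$n_1,n_2\ll N,\qquad n_3\ll\theta N,\qquad N:=x(M_0/\theta)^{1/2}.$$
There are $O(X/D_i)$ positive integers up to $X$ which are divisible by the square of some $d_i\asymp D_i$. Two coordinates determine $n$, and $n$ determines $m$ up to $O((M_0/\theta)^\eps)$ choices. So the number of such $m$ is
$$\ll(M_0/\theta)^\eps x^2A_0DQ,\qquad Q:=\min(D_1,D_2,D_3/\theta).$$
Since $Q^2\leq D$ and $Q^3\leq D/\theta$, we have $Q\leq D^{(1-\varrho)/2}\theta^{-\varrho}$.

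Always $r_\theta(m)\geq M^{-1/2}$, because $|n_1n_3|\geq1$. We sum dyadically over $x\leq Q^{-1/2}$ and bound the other $m$ trivially. This gives
$$\sum_m\big(1+r_\theta(m)^{-2\kappa}\big)\ll(M_0/\theta)^\eps M_0^{\eta/8}A_0DQ^\kappa$$
in the present range. Its contribution to the sum of the lemma is thus
$$\ll A_0^{-\eta/2}D^{1+\eta-\kappa(3+\varrho)/2}\theta^{-\varrho\kappa-\eps},$$
which is summable over the dyadic values of $A_i,D_i$.
\end{proof}

\subsection{Continuation of the series}

Put $\tilde\zeta(w):=\zeta(w)(w-1)/w$.

\begin{proposition}\label{cont}
For $3/5+\delta<\kappa<1+\eta/8$, we have
\begin{equation}\label{Ucont}
\cU=3KG-3g_2H+g_3\,\mathcal N/\tilde\zeta(w),
\end{equation}
where $\mathcal N$ is holomorphic in $(s,\lambda)$. If $\kappa\geq5/8+\delta$, then $\|\mathcal N\|_T\ll T^{\kappa/5+3\eta}$.
\end{proposition}

\begin{proof}
On $x_1x_2x_3\neq0$, take a smooth partition of unity $\sum_{i,\theta}\chi_{i,\theta}=1$, homogeneous of degree $0$, with $1\leq i\leq3$ and $\theta\in\{1,\frac12,\frac14,\dots\}$. We require that $\chi_{3,\theta}$ be supported where $|x_1|\asymp|x_2|$ and $|x_3|\asymp\theta|x_1|$, and be a function of $x_3/(\theta x_1)$ with uniformly bounded derivatives of each order. The cases $i=1,2$ are symmetric. By Lemmas \ref{mellin} and \ref{decomp}, formula \eqref{Ucont} holds for $\kappa>1$, with
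\begin{equation}\label{N}
\mathcal N=\sum_{i,\theta}\sum_m\zeta(w)\beta(M)M^{-w}\,\cE(M^{-1/2}L_m,\chi_{i,\theta}\Phi).
\end{equation}
We claim that
\begin{equation}\label{sector}
\|\cE(M^{-1/2}L_m,\chi_{3,\theta}\Phi)\|_T\ll T^{2\eta+\eps}\min(1,T\theta)^{3/5}(M/\theta)^{\eta/4}\big(1+r_\theta(m)^{-2\kappa}+r_1(m)^{-2\kappa}\big).
\end{equation}
The quantity $\cE$ is linear in the function and independent of the coordinates. In all the coordinates used below, $Y\ll(M/\theta)^{1/2}$.

In the coordinates \eqref{coord}, $\theta^{-\lambda}\chi_{3,\theta}\Phi_{13}$ satisfies the hypothesis of Lemma \ref{eis}(b) with $\Omega=1$. So does $\theta^{-\lambda}\chi_{3,\theta}\Phi_{23}$, after replacing $x_1$ by $x_2$, which changes lengths by bounded factors. This is enough for these two terms when $T\theta\gg1$. When $T\theta$ is small we keep them together. On the support,
$$\Phi_{13}+\Phi_{23}=\Phi_{13}\cdot\big(1-(1+\theta y_2/y_1)^{-s}\big),$$
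and the last factor is $O(T\theta)$, together with its derivatives in $y_2/y_1$. We gain a factor $T\theta$.

It remains to treat $\Phi_{12}$. If $1/\theta\leq T^{1-\eps}$, we apply Lemma \ref{eis}(b) to $\theta^{2\lambda}\chi_{3,\theta}\Phi_{12}$, in the coordinates $(x_1,x_2)$ and with $\Omega=1/\theta$. Here $r\asymp r_1(m)$ and $\theta^{-2\eta}\leq T^{2\eta}$. Otherwise we apply Lemma \ref{eis}(a) to $\theta^{2\lambda-w}\chi_{3,\theta}\Phi_{12}$ in the coordinates \eqref{coord}, and use $\theta^{\kappa-2\eta}T^{3/5}\leq(T\theta)^{3/5}$ and $T\theta\leq T^\eps$. This proves \eqref{sector}.

By \eqref{beta}, \eqref{sector} and Lemma \ref{short}, the norms of the terms of \eqref{N} have sum
$$\ll T^{2\eta+\eps}\sum_\theta\min(1,T\theta)^{3/5}\theta^{-\varrho\kappa-\eta/4-\eps}\ll T^{\varrho\kappa+3\eta}.$$
With $\varrho=\frac13$, this shows that \eqref{N} converges locally in $L^2$, hence locally uniformly, in the stated domain. With $\varrho=\frac15$ it gives the required bound.
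\end{proof}

\section{Second counting method: higher cumulants}

Let $h$ be an integer, and let $q=\prod_{p\leq y}p$, where $y$ is a fixed power of $h$. For $n$ uniformly distributed modulo $q$, consider, as in \cite{MV86,MS}, the random variable
$$X:=\frac q{\varphi(q)}\#\{1\leq d\leq h:(n+d,q)=1\}=h+\sum_{\substack{\alpha\in q^{-1}\Z/\Z\\ \alpha\neq0}}c_0(\alpha)E_h(\alpha)\e(n\alpha).$$
Here $E_h(\alpha):=\sum_{1\leq d\leq h}\e(d\alpha)\ll\min(h,1/\|\alpha\|)$.

\begin{proposition}\label{cum}
For fixed $k\geq2$, the $k$th cumulant of $X$ is $O(h^{\mathfrak e_k+\eps})$.
\end{proposition}

\begin{proof}
We expand by multilinearity. The joint cumulant of $\e(n\alpha_1),\dots,\e(n\alpha_k)$ is $O(1)$. Write $\alpha_I=\sum_{i\in I}\alpha_i$, so that the mixed moments are $1_{\alpha_I=0}$. If the joint cumulant is not zero, then $\alpha_1+\dots+\alpha_k=0$ and
\begin{equation}\label{conn}
\text{for each non-empty proper $S$, there is $I$ with $\alpha_I=0$ and $\alpha_{I\cap S}\neq0$.}
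\end{equation}
Indeed, if \eqref{conn} fails for $S$, all mixed moments factor between $S$ and $S^c$, and the cumulant vanishes. Let $q_i$ be the denominator of $\alpha_i$. Since $q/\varphi(q)\ll\log h$, it suffices to bound the sum of $\prod_i|E_h(\alpha_i)|/q_i$ over such tuples.

Let $g_I$ be the product of the primes which divide $q_i$ exactly for $i\in I$, and let $r=\prod_Ig_I$. The relation $\sum\alpha_i=0$ forces $g_I=1$ for $|I|=1$, and leaves at most $q_1\cdots q_k/r$ tuples with given denominators. With $\omega(r)$ the number of prime factors of $r$, Rankin's trick shows that the tuples with $\omega(r)>\eps\log h$ contribute at most
$$h^k\sum_{\substack{r\mid q\\ \omega(r)>\eps\log h}}\frac{2^{k\omega(r)}}r\leq\frac1h\prod_{p\leq y}\Big(1+\frac{2^k\e^{(k+1)/\eps}}p\Big)\ll1 .$$
For the others, $\log r\ll(\log h)^2$. They fall into $(\log h)^{O(1)}$ ranges
$$g_I\asymp h^{x_I},\qquad\min(h,1/\|\alpha_i\|)\asymp h^{t_i}\qquad(x_I\geq0,\ 0\leq t_i\leq1).$$

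Consider a non-empty range. The non-zero fraction $\alpha_{I\cap S}=-\alpha_{I\smallsetminus S}$ of \eqref{conn} has denominator $O(h^{c(S)})$, and its distance to $\Z$ is $O(h^{-\min_St_i})$. After increasing $x_{\{1,\dots,k\}}$ by $O(1/\log h)$, the hypothesis of Lemma \ref{order} is satisfied. Take the ordering it provides, and choose the $\alpha_i$ from the last to the first. After each choice we also fix the $g_I$ with $i\in I$, in at most $2^{k\omega(r)}\leq h^{k\eps}$ ways.

When we come to $\alpha_i$, the $\alpha_j$ with $j\notin S_i\cup i$ are known. If $i\in I$ and $I\cap S_i=\emptyset$, the component of $\alpha_i$ with denominator $g_I$ is determined by the relation $\sum\alpha_j=0$. The rest of $\alpha_i$ has denominator $gg'$. Here $g'$ is the product of the $g_I$ with $i\in I\subset S_i\cup i$, and $g$, the product of the remaining ones, is known. Distinct fractions of this form are separated by $\gg h^{-\iota(i,S_i)}$, and ours lies in a known interval of length $O(h^{-t_i})$. So there are $O(1+h^{\iota(i,S_i)-t_i})$ choices for $\alpha_i$.

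Since $\sum_i\iota(i,S_i)=\sum_ic(i)$, we have $\prod_iq_i\asymp\prod_ih^{\iota(i,S_i)}$. The range therefore contributes
$$\ll h^{k^2\eps}\prod_i\big(1+h^{t_i-\iota(i,S_i)}\big)\ll h^{\mathfrak e_k+k^2\eps}.\qedhere$$
\end{proof}

\section{Proof of Theorem \ref{main}}

\subsection{Passage to the limit}

Put $F:=\Pi\,\cU$, where
$$\Pi(s,\lambda):=s^{-6}(s-3)(s-1)(s-1+2\lambda)^2(s-1+4\lambda)(3w-2)\,\tilde\zeta(w)\,\tilde\zeta(4w-2).$$
Let $\eta>0$. By Lemmas \ref{euler} and \ref{mellin} and Proposition \ref{cont}, $F$ is holomorphic for $\sigma>3/5+2\delta$. Note that $\zeta(2w-1)/\zeta(w)$ is regular at $w=1$.

We apply Lemma \ref{tube}, with $\delta$ arbitrarily small. It shows that $\cU(s):=\cU(s,0)$ is meromorphic for $\sigma>3/5$. Its only possible poles are $3$, $1$, $2/3$ and the zeros of $\zeta(s)\zeta(4s-2)$. Away from these points, $\cU(s,\lambda)\to\cU(s)$ locally uniformly as $\lambda\to0^+$. By \eqref{Ucont} and Cauchy's formula on small circles,
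\begin{equation}\label{sing}
\cU(s)-3K(s,0)G(s,0)\ \text{ is holomorphic where }\tfrac35<\sigma<1\text{ and }\zeta(s)\neq0 .
\end{equation}
By \eqref{K} and Lemma \ref{euler}, $\cU(s)$ has a simple pole at $2/3$ with residue $C$. We have $C>0$, since $\zeta(1/3)$ and $\zeta(2/3)$ are both negative.

\subsection{The residue at $1$}

Put $s=1+x$ and $\cL=\log h-B$. The residue of $\cU(s)h^{s-1}$ at $1$ is the limit as $\lambda\to0^+$ of $I_1+I_2+I_3$, where
$$I_1:=3\Res_{x=-4\lambda}KGh^x,\qquad I_2:=-3\Res_{x=-2\lambda}g_2Hh^x,\qquad I_3:=2\mathfrak m(\lambda).$$
Dots will denote terms of order at least three in $(x,\lambda)$. From \eqref{J},
$$J(1-4\lambda,\lambda)=-4\sin^2(\pi\lambda)\,\mathrm B(2\lambda,1-4\lambda)-2\pi\tan\pi\lambda=-4\pi^2\lambda\big(1+\tfrac23\pi^2\lambda^2+\cdots\big).$$
Hence
$$\log K(1-4\lambda,\lambda)=4B\lambda+8\lambda^2+\cdots,\qquad\log g_2(1+x)=-Bx+\big(\tfrac12+\tfrac{\pi^2}{24}\big)x^2+\cdots.$$
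Formula \eqref{Gp} reduces to
$$\frac{G_p(1-4\lambda,\lambda)}{1+\varpi}=\frac1{(1+\varpi-\varpi z^2)^2}+\frac{2\varpi}{1+\varpi-\varpi z^2}+\frac\varpi{z^2}-\frac{\varpi(1-\varpi)}z .$$
With $\ell=\lambda\log p$ and $\ell'=x\log p$, this and \eqref{Hp} give
\begin{align*}
\log\frac{G_p(1-4\lambda,\lambda)}{(1+\varpi)^3}&=-\frac{3\ell}p+\frac{11\varpi+24\varpi^2+16\varpi^3}{2(1+\varpi)^2}\ell^2+\cdots,\\
\log\frac{H_p(1+x,\lambda)}{(1+\varpi)^3}&=-\frac{3\ell}p+\varpi\ell'^2+\frac\varpi{1+\varpi}\ell\ell'+\frac{3\varpi}{2(1+\varpi)^2}\ell^2+\cdots.
\end{align*}
We sum over $p$ after removing the polar zeta factors of Lemma \ref{euler}, using
\begin{align*}
-\log(1-p^{-1-x})&=\log(1+\varpi)-\varpi\ell'+\tfrac12\varpi(1+\varpi)\ell'^2+\cdots,\\
\log\big(x\zeta(1+x)\big)&=\gamma x-\tfrac12(\gamma^2+2\gamma_1)x^2+\cdots.
\end{align*}
The term $-3\ell/p$ then gives $3E\lambda$, where $E:=\gamma+\sum_p(\log p)/(p(p-1))$. A quadratic coefficient $f(\varpi)(\log p)^2$ gives
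$$[f]:=\sum_p(\log p)^2\big(f(\varpi)-f'(0)\varpi(1+\varpi)\big)-(\gamma^2+2\gamma_1)f'(0).$$
We obtain
\begin{align*}
I_1&=\frac3{8\lambda^2}\exp\big\{(3E-4\cL)\lambda+a\lambda^2+\cdots\big\},\\
g_2Hh^x&=-\frac{x+3\lambda}{2\lambda x(x+2\lambda)^2}\exp\big\{\cL x+3E\lambda+a_{20}x^2+a_{11}x\lambda+a_{02}\lambda^2+\cdots\big\},
\end{align*}
with
$$a-a_{02}=8+\Big[\frac{4\varpi(1+2\varpi)}{1+\varpi}\Big],\qquad a_{20}=\frac12+\frac{\pi^2}{24}+[\varpi],\qquad a_{11}=\Big[\frac\varpi{1+\varpi}\Big].$$
After division by $\exp(3E\lambda+a_{02}\lambda^2)$, and up to $O(\lambda)$, the terms $I_1,I_2,I_3$ are respectively
$$\frac3{8\lambda^2}-\frac{3\cL}{2\lambda}+3\cL^2+\frac38(a-a_{02}),\qquad-\frac9{8\lambda^2}+\frac{3\cL}{2\lambda}-\frac34\cL^2-\frac32(a_{20}-a_{11}),\qquad\frac3{4\lambda^2}.$$
The poles cancel, and
$$\Res_{s=1}\cU(s)h^s=h\Big(\frac94\cL^2+\frac94-\frac{\pi^2}{16}+\frac32[\varpi]\Big)=h\big(P(\cL)+6\cL-4\big).$$
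The leading coefficient agrees with \eqref{dlB}.

For real $h\geq1$, put $\Delta^*(h):=U(h,0)-\Res_{s=1}\cU(s)h^s-Ch^{2/3}$. By \eqref{R2} and \eqref{RU}, we have $\Delta(h)=\Delta^*(h)+O(h^{1/2+\eps})$ for integers $h$. On $[n,n+1]$ the functions $S_2,S_3$ are affine, so \eqref{R2} gives
$$U''(h,0)=12h-6\big(S_2(n+1)-S_2(n)\big)\ll n^{1/2+\eps}.$$
Thus $\Delta^*$ differs by $O(h^{1/2+\eps})$ from the piecewise linear interpolation of $\Delta$. It suffices to prove the theorem for $\Delta^*$.

\subsection{Upper bounds}

Littlewood's argument \cite[\S14.2]{T} gives $\zeta(s)^{\pm1}\ll|\tau|^\eps$ for $\sigma\geq\Theta+\delta$, $|\tau|\geq1$. We check the hypothesis on \eqref{L1}, with $\sigma_0=\frac12+\frac14\Theta+2\delta\geq\frac58+2\delta$ and $b=\delta/2$. For $\sigma>\sigma_0$ we have $\tilde\zeta(4w-2)\ll(1+|\tau|)^\eps$.

When $\kappa\geq1+\eta/16$, Lemma \ref{mellin} suffices. Otherwise we use \eqref{Ucont}, and bound the integral of each term of $F$ over $|\tau|\asymp T$, for $T$ large.
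\begin{itemize}
\item By convexity, $\zeta(2w-1)\zeta(3w-1)\zeta(w+\lambda)\ll T^{3/8+1/16+3/16}=T^{5/8}$. By \eqref{K}, the first term contributes $O(T^{5/8-\sigma})$.
\item By the mean square of $\zeta(s+2\lambda)$, the second contributes $O(T^{1/2-\sigma+\eps})$.
\item By Proposition \ref{cont}, the third contributes $O(T^{1/2-4\sigma/5+4\eta})$.
\end{itemize}
All three are $O(T^{-\delta})$. By Lemma \ref{tube}, the integral \eqref{L1} is bounded for $\lambda=0$ and $\sigma>\sigma_0+\delta$.

We now move the line of integration in
$$U(h,0)-2h^3=\frac1{2\pi i}\int_{(5)}\frac{F(s,0)}{\Pi(s,0)}h^s\dd s .$$
If $\Theta<1$, we move it to $\sigma=\vartheta+4\delta$. To the right of this line, $1/\Pi\ll|\tau|^\eps$ for $|\tau|\geq1$. The horizontal integrals tend to $0$ along a suitable sequence of heights, since the bound for \eqref{L1} is uniform in $\sigma$. We cross the poles at $3$, $1$ and possibly $2/3$, and obtain $\Delta^*(h)\ll h^{\vartheta+4\delta}$ for all small $\delta$.

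Whatever the value of $\Theta$, subharmonicity shows that $(1+|\tau|)^b\max_{9/10\leq\sigma\leq5}|F(s,0)|$ is integrable. We may then move the line to $\sigma=1-c_1/\log(2+|\tau|)$, on which $1/\zeta(s)\ll\log(2+|\tau|)$. This gives
$$\Delta^*(h)\ll h^{2/3}+h\sup_\tau h^{-c_1/\log(2+|\tau|)}(1+|\tau|)^{-b/2}\ll h\,\e^{-c\sqrt{\log h}}.$$
This proves (i), including the case $\Theta=1$. It also shows that the Riemann hypothesis implies \eqref{RH}.

\subsection{Oscillations}

If the Riemann hypothesis holds, let $\rho$ be any non-trivial zero. Otherwise, let $\rho$ be a zero with $\Re\rho>\frac12$ and with least positive ordinate. Put $s_0=\frac12+\frac14\rho$. None of the three points
$$s_0=\tfrac12+\tfrac14\rho,\qquad2s_0-1=\tfrac12\rho,\qquad3s_0-1=\tfrac12+\tfrac34\rho$$
is a zero of $\zeta$. Indeed, they lie off the critical line. In the second case their ordinates are also positive and smaller than that of $\rho$, and the zeros are symmetric about the critical line.

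We have $K(s_0,0)\neq0$ by \eqref{K}, and $\zeta(2-s_0)^2G^*(s_0,0)\neq0$ by Lemma \ref{euler}. Since $\zeta(4s_0-2)=0$, it follows from \eqref{sing} that $\cU(s)$ has a pole at $s_0$.

The integral $\int_1^\infty\Delta^*(h)h^{-s-1}\dd h$ equals $\cU(s)$ minus its principal parts at $3$, $1$ and $2/3$. It is regular at every real $s>3/5$ and has a pole at $s_0$. Landau's oscillation theorem \cite[\S15.1]{MV07} gives
$$\Delta^*(h)=\Omega_\pm\big(h^{1/2+\Re\rho/4}\big).$$
The exponent is at least $5/8$, and exceeds $5/8$ if the Riemann hypothesis fails. This proves (ii) and completes the proof of (iii).\qed

\section{Proof of Theorem \ref{odd}}

Take $y=h^{k+1}$ in Section 4, and put $Q=q/\varphi(q)\ll\log h$. Let $R_j^*$ be the sum $R_j(h)$ with all singular series truncated to $p\leq y$. The omitted factors are $1+O(p^{-2})$, so $R_j^*=R_j(h)+O(1)$ for $j\leq k$. As formal power series in $z$,
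$$\sum_{j\geq0}R_j^*\frac{z^j}{j!}=\E\prod_{1\leq d\leq h}\big(1-z+zQ1_{(n+d,q)=1}\big)=(1-z)^h\,\E\,\e^{uX},\qquad u:=\frac1Q\log\Big(1+\frac{Qz}{1-z}\Big).$$
Write the logarithm of this series as $\sum_jU_jz^j/j!$. Then $U_1=0$, $U_2=R_2^*$ and $U_3=R_3^*$. Each $U_j$ is a linear combination of $h$ and of the cumulants of $X$ of orders $2,\dots,j$, whose coefficients are polynomials in $Q$. Proposition \ref{cum} therefore gives $U_j\ll h^{\mathfrak e_j+\eps}$.

Now $R_k^*$ is the sum of $\prod_IU_{|I|}$ over the partitions of $\{1,\dots,k\}$ into blocks $I$ of size at least two. The saving $j/2-\mathfrak e_j$ is $0$ for $j=2$, is $\frac12$ for $j=3,4$, and is $1$ for $j\geq5$. Since $k$ is odd, some block has odd size. The total saving is thus at least $1$, unless the partition consists of one triple and $(k-3)/2$ pairs. There are $\binom k3\mu_{k-3}$ such partitions. Hence
$$R_k(h)=\binom k3\mu_{k-3}R_2(h)^{(k-3)/2}R_3(h)+O(h^{k/2-1+\eps}),$$
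and \eqref{R2} completes the proof.\qed

\end{document}
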